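\documentclass[11pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{The disappearance of a flat side under the $\alpha$-Gauss curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under the $\alpha$-Gauss curvature flow, a flat side of a convex hypersurface in $\R^{n+1}$ persists for a positive time and then disappears. We prove that for all non-degenerate data with the symmetry of a regular $n$-dimensional polytope, it disappears as a round ball, at an anomalous self-similar rate. We also prove that this singularity is stable under arbitrary convex perturbations once balls are replaced by ellipsoids, and that a dense set of ellipsoids occurs. The results hold for all $n\ge 2$ and all $\alpha>1/n$.
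\end{abstract}

\maketitle

\section{Introduction}

Chau and Weinkove \cite{CW} recently gave a new proof that the boundary of a flat side stays smooth for a short time under the $\alpha$-Gauss curvature flow (cf.\ \cite{DH}). By work of Daskalopoulos-Lee \cite{DL2} and Huang-Wang-Zhou \cite{HWZ,HWZ2}, it stays smooth for as long as the flat side exists. These results stop short of the moment when the flat side disappears and the free boundary becomes singular.

In this paper we study that singularity. Firey \cite{F} asked for the final shape of a worn stone, and the answer is a sphere \cite{A1,AGN,BCD}. We ask for the final shape of a flat side. The answer we find is an ellipsoid, which need not be round, and whose size is governed by an exponent that dimensional analysis does not determine.

Fix $n\ge2$ and $\alpha>1/n$, and put
$$q=1/\alpha,\qquad \sigma=n-q>0.$$
Let $\mathcal K$ be the set of convex bodies $\Omega\subset\{x_{n+1}\ge0\}$ in $\R^{n+1}$ whose \emph{flat side} $\Omega\cap\{x_{n+1}=0\}$ has nonempty interior in $\R^n$. A sequence converges in $\mathcal K$ if both the bodies and their flat sides converge in the Hausdorff distance. Let $\Sigma^t=\partial\Omega_t$ be the weak solution of
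\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=-K^\alpha\nu
\end{equation}
starting at $\partial\Omega$, where $K$ is the Gauss curvature and $\nu$ is the outer normal. Write $\Sigma_1^t=\Omega_t\cap\{x_{n+1}=0\}$, and let $T>0$ be the supremum of the times at which $\Sigma^t_1$ has nonempty interior. The lower part of $\Sigma^t$ is a graph $x_{n+1}=u(x,t)$, which near the flat side approximately solves
\begin{equation}\label{model}
u_t=(\det D^2u)^\alpha.
\end{equation}

In Section \ref{secmodel} we find an exponent $\beta=\beta(n,\alpha)\in(2,1+n/\sigma)$ and a radial self-similar solution $U$ of \eqref{model}, with $U(x,0)=c|x|^\beta$, whose flat side at time $t<0$ is the ball of radius $(-t)^\gamma$. Here and below,
\begin{equation}\label{exps}
\gamma=\frac{1}{2n\alpha-(n\alpha-1)\beta},\qquad a=\beta\gamma,\qquad b=a-\gamma.
\end{equation}
Each ellipsoid $E=A\overline B_1$ then gives a solution $U_E(x,t)=|\det A|^{2/\sigma}U(A^{-1}x,t)$. We say that the flat side \emph{focuses with shape $E$} if there is $x_*\in\R^n$ such that, as $\tau\downarrow0$,
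\begin{equation}\label{focus}
\tau^{-\gamma}\big(\Sigma_1^{T-\tau}-x_*\big)\to E,\qquad \tau^{-a}u(x_*+\tau^\gamma x,\,T+\tau t)\to U_E(x,t).
\end{equation}
The first limit is in the Hausdorff distance and the second is locally uniform on $\R^n\times(-\infty,0]$.

Our first result assumes neither symmetry nor regularity.

\begin{theorem}\label{thmstable}
The set $\mathcal O$ of bodies whose flat side focuses with some ellipsoidal shape $E$ is open in $\mathcal K$. On $\mathcal O$ the ellipsoid $E$ depends continuously on $\Omega$, and its values are dense among all ellipsoids centered at the origin. For $\Omega\in\mathcal O$ the errors in \eqref{focus} are bounded by a positive power of $\tau$, and as $x\to x_*$,
\begin{equation}\label{reg}
u(x,T)=(1+o(1))\,U_E(x-x_*,0),\qquad |D^ju(x,T)|\le C_j|x-x_*|^{\beta-j}\quad\text{for all }j.
\end{equation}
\end{theorem}

Thus $\beta$ is the exact order of contact of $\Sigma^T$ with its tangent plane at $x_*$. The situation is different for the porous medium equation. There the radial hole-filling solutions of Aronson-Graveleau \cite{AG} attract radial data \cite{AA1}, but are unstable to elongation \cite{AA2,AABL}. For \eqref{model}, affine invariance makes elongation a neutral mode.

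Our second result is global. Call $\Omega$ \emph{non-degenerate} if it satisfies conditions (I1)--(I3) of \cite{HWZ}. It suffices that $\partial\Omega$ be smooth with positive curvature away from the flat side, that the flat side have a smooth strongly convex boundary, and that the pressure $u^{\sigma/(\sigma+1)}$ be smooth up to this boundary with nonzero gradient there. This is the setting of \cite{CW}, without the requirement that $2/\sigma$ be an integer.

\begin{theorem}\label{thmsym}
Let $\Omega$ be non-degenerate and invariant under an irreducible finite reflection group acting on $(x_1,\dots,x_n)$. Then the flat side focuses with shape a ball.
\end{theorem}

For surfaces in $\R^3$, the hypothesis is the symmetry of a regular polygon, for example a triangle or a square. No closeness to rotational symmetry is required. By Theorem \ref{thmstable}, every convex body near such an $\Omega$ has a flat side that disappears as an ellipsoid, at the same rate. We do not prove that $\mathcal O$ contains every non-degenerate body; that question remains open.

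The closest earlier work is by Daskalopoulos-Lee \cite{DL1}, who treated surfaces of revolution with $n=2$ and $\alpha=1$. They bounded the H\"older regularity at time $T$ from above and from below, with a gap between the bounds, and identified the radial profile for \eqref{model}. In that case $U_r/r$ is the Aronson-Graveleau solution of $\omega_t=\frac12\Delta\omega^2$ in $\R^4$. We know of no earlier description of the singularity without rotational symmetry.

Theorem \ref{thmstable} is proved by improvement of flatness, in the spirit of Savin \cite{S} and Kienzler-Koch-V\'azquez \cite{KKV}. For Theorem \ref{thmsym} we first show that the level sets of $u$ become round at a power rate. We then compare the steepness of $u$ with that of $U$. In the radial setting this kind of comparison is made by counting intersections \cite{AA1}. That tool is not available here, and we replace it by a maximum principle for a function of $x$, $u$ and $Du$.

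The paper is arranged as follows. Section \ref{secdual} recalls the facts we need and passes to the Legendre transform. Section \ref{secmodel} constructs $U$ and analyzes the linearized equation. Theorems \ref{thmstable} and \ref{thmsym} are proved in Sections \ref{secstable} and \ref{secsym}.

\section{Weak solutions and the dual equation}\label{secdual}

This section collects known results and fixes notation. We write $f\approx g$ if $f/g$ lies between two positive constants.

Every convex body generates a unique weak solution of \eqref{flow}. It is a limit of smooth strictly convex solutions, it respects inclusion, and it shrinks to a point at a finite time $T_*$ \cite{A2}. A flat side with nonempty interior persists for a positive time \cite{A2,H}, so $\Sigma_1^T$ has empty interior. The speed is bounded on compact subintervals of $(0,T_*)$ \cite{A2,T}. By Chow's Harnack inequality \cite{Ch}, $t^{n\alpha/(n\alpha+1)}K^\alpha$ is nondecreasing in $t$ at each fixed normal.

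As in \cite{HWZ}, we work with the Legendre transform $v(y,t)=\sup_x\,(x\cdot y-u(x,t))$. For $t\le T$ we have $v(0,t)=0$, and $\Sigma_1^t$ is the subdifferential of $v(\cdot,t)$ at $0$. The flow becomes
\begin{equation}\label{dual}
-v_t=G(y)(\det D^2v)^{-\alpha},\qquad G(y)=(1+|y|^2)^{-\frac{(n+2)\alpha-1}{2}},
\end{equation}
and \eqref{model} corresponds to $G\equiv1$. Where $v$ is smooth we put
$$x=Dv,\quad z=x\cdot y-v=u(x,t),\quad r=|x|,\quad \rho=|y|,\quad F=-v_t,\quad M=(v^{ij})=(D^2v)^{-1}.$$
Then \eqref{dual} reads $\log\det D^2v+q\log F=\Gamma$, where $\Gamma=q\log G$. Its linearization is
$$L=v^{ij}\partial_{ij}-\frac qF\,\partial_t.$$
We have $Ly=0$, $Lx=D\Gamma$ and $Lz=\sigma+y\cdot D\Gamma$. For any function $\Phi(x,y)$,
\begin{equation}\label{chain}
L\Phi=v_{ij}\Phi_{x_ix_j}+2\Phi_{x_iy_i}+v^{ij}\Phi_{y_iy_j}+\Phi_x\cdot D\Gamma.
\end{equation}

We always treat the \emph{axis} $\{y=0\}$ as part of the boundary. A \emph{lower barrier} is a continuous function which, off the axis, is smooth, has positive definite Hessian, and satisfies \eqref{dual} with $\ge$ in place of $=$. Upper barriers satisfy the reverse inequality. A barrier that is correctly ordered with $v$ on the parabolic boundary of a region and on the axis is so ordered throughout the region. This follows from the classical maximum principle applied to the smooth approximations of $v$.

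Finally, a \emph{rescaling} of $v$ is a function
\begin{equation}\label{rescale}
\Lambda^{-1}\big[v(Ay,t_0+st)-x_0\cdot Ay\big],\qquad \Lambda^{n+q}=s^q(\det A)^2.
\end{equation}
It solves \eqref{dual} with $G(Ay)$ in place of $G(y)$. We call $A$ its matrix, and again write $T$ for the time at which its flat side disappears. The self-similar rescalings have $A=s^bI$ and $\Lambda=s^a$.

\section{The self-similar solution and its linearization}\label{secmodel}

\subsection{Construction}
For a radial function $U$ and an exponent $\beta$, set
$$P=\frac{rU_r}{U},\qquad Q=\frac{rU_{rr}}{U_r},\qquad m=\frac{Q+1-\beta}{P-\beta}.$$

\begin{proposition}\label{propU}
There are $\beta\in(2,2n/\sigma)$ and a continuous function $U\ge0$ on $\R^n\times\R$, radial and convex in $x$, with the following properties.
\begin{enumerate}
\item[(i)] $U(s^\gamma x,st)=s^aU(x,t)$ for $s>0$, and $\{U=0\}=\{t\le0,\ r\le(-t)^\gamma\}$. Where $U>0$ and $x\neq0$, the function $U$ is a smooth solution of \eqref{model} with $D^2U>0$.
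\item[(ii)] The variable $P\in(0,\infty)$ parametrizes the orbits of this scaling in $\{U>0,\ r>0\}$. Both $Q$ and $m$ are smooth functions of $P$, with $0<m<1$ and $dQ/dP>0$. Near $P=\infty$, $m$ is analytic in $1/P$, with limit $1/(1+\sigma)$.
\item[(iii)] The Legendre transform $V$ of $U$ satisfies $V(y,-1)=\rho f(\rho^\sigma)$ for small $\rho$, where $f$ is analytic, $f(0)=1$ and $f'(0)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\beta_1=2n/\sigma$. For $\beta<\beta_1$, the function $|t|^a\phi(r/|t|^\gamma)$ solves \eqref{model} exactly when
\begin{equation}\label{ode}
\big(\phi''(\phi'/r)^{n-1}\big)^\alpha=\gamma\,\phi\,|P-\beta|,
\end{equation}
with $P>\beta$ for $t<0$ and $P<\beta$ for $t>0$. Let a dot denote $r\,d/dr$. Logarithmic differentiation gives
\begin{equation}\label{system}
\dot P=-P(1-m)(P-\beta),\qquad \dot Q=Q\big[m(n\beta-\sigma P)-n(\beta-2)\big].
\end{equation}
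Conversely, each trajectory with $Q>0$ gives a solution of \eqref{ode}, unique up to $\phi\mapsto\lambda^{\beta_1}\phi(\cdot/\lambda)$. We consider \eqref{system} for all $\beta\in[2,\beta_1]$, and note that $(P-\beta)\dot m=\dot Q-m\dot P$.

\emph{The free boundary.} In the variables $\zeta=1/P$ and $m$, the system is analytic near $\zeta=0$ after multiplication by $\zeta$:
$$\zeta\dot\zeta=\zeta(1-m)(1-\beta\zeta),\qquad \zeta\dot m=m\big(1-(1+\sigma)m\big)+O(\zeta).$$
The point $(0,1/(1+\sigma))$ is a saddle. Its unstable manifold is an analytic graph $m=m(\zeta)$ that depends continuously on $\beta$. Along it, $r$ is analytic in $\zeta$ with positive derivative, and we normalize $r=1$ at $\zeta=0$. Also $\phi=\zeta^{1+1/\sigma}f_1(\zeta)$ and $\phi'=\zeta^{1/\sigma}f_2(\zeta)$, with $f_1,f_2$ analytic and positive. Hence $r=V_\rho$ is analytic in $\rho^\sigma$, which gives (iii).

\emph{The profile for $t<0$.} This trajectory starts in the region $\{P>\beta,\ 0<m<1,\ \dot Q<0\}$, where $P$ and $Q$ decrease. It cannot leave through $m=1$, since there $\dot P=0$ and $\dot Q=Q(2n-\sigma P)$. So one of the following occurs:
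\begin{enumerate}
\item[(a)] it leaves through $m=0$;
\item[(b)] it leaves through $\dot Q=0$ with $0<m<1$, or it stays in the region and tends to the equilibrium $(\beta_1,\beta_1-1)$, with $\beta<\beta_1$;
\item[(c)] it stays in the region and tends to $(\beta,\beta-1)$ as $r\to\infty$.
\end{enumerate}
Case (a) is impossible for $\beta=2$, when $m=0$ is invariant. For $\beta>2$ the exit is transversal, so (a) is an open condition on $\beta$. The exit in (b) is also transversal, since there $\dot m>0$ and $\dot P<0$, so that $m(n\beta-\sigma P)$ is strictly increasing. The linearization at the equilibrium has determinant $\sigma PQ>0$. If a trajectory approaches it monotonically, the eigenvalues must therefore be real and negative, and the equilibrium is a sink. Hence (b) is open too.

For $\beta=2$ the region lies in $\{P>\beta_1\}$, so (b) holds. For $\beta=\beta_1$ we have $\dot Q<0$ whenever $P>\beta$ and $0\le m\le1$, which excludes (b). Moreover, in that case
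$$\dot m=-\sigma Qm-(1-m)\Big(\frac{q\beta Q}{P-\beta}-mP\Big),$$
which is bounded above by a negative constant for $P$ near $\beta$. This excludes (c), so (a) holds. By connectedness, (c) holds for some $\beta\in(2,\beta_1)$, which we now fix.

Let $m_*(P)=n(\beta-2)/(n\beta-\sigma P)$, and note that $0<m_*(\beta)<1$. For $P$ near $\beta$ the trajectory has $m<m_*(P)$. So $P-\beta$ decays like a power of $r$, and $\phi/r^\beta$ has a positive limit.

\emph{The profile for $t>0$.} The point $(P,Q)=(0,1)$ is a saddle. Its unstable manifold enters the region $\{0<P<\beta,\ m_*(P)<m<1\}$, where $P$ and $Q$ increase. This region is forward invariant. Indeed, $\dot m<0$ on $m=1$, and on $m=m_*$ we have
$$\dot m=\frac{m\dot P}{\beta-P}>\frac{\sigma m\dot P}{n\beta-\sigma P}=\dot m_*.$$
So the trajectory tends to $(\beta,\beta-1)$. If $m_*(\beta)<m_1<1$, then $\dot m\to-\infty$ as $P\to\beta$ in the set $\{m\ge m_1\}$. Thus eventually $m<m_1$, and again $\phi/r^\beta$ has a positive limit. As $r\to0$, $\phi$ has a positive limit and $\phi'\to0$.

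Scale the second profile so that the two limits of $\phi/r^\beta$ agree. Then $U$, $U_r$, $U_{rr}$, and hence $U_t$, are continuous across $\{t=0,\ r>0\}$. So $U$ is a classical solution there, and it is smooth by parabolic regularity. The quantity $m=rU_{rt}/(PU_t)$ is smooth and equals $m_*(\beta)$ at $t=0$. Since $P_t=P(m-1)U_t/U<0$, we may use $P$ as a parameter across $t=0$. Finally, $\dot P$ and $\dot Q$ have the same sign on both branches, and $dQ/dP=m>0$ at $P=\beta$.
\end{proof}

\subsection{The linearized equation}
Write $F_0=-V_t$, $\tau=-t$ and $\eta=\rho/\tau^b$, and let $L_0$ be the operator $L$ of $V$. Since $L_0F_0=0$, we have $L_0(F_0\psi)=q(\mathcal S\psi-\psi_t)$, where
$$\mathcal S\psi=\frac{F_0}{q}\left(\frac{\psi_{\rho\rho}+2(\log F_0)_\rho\psi_\rho}{V_{\rho\rho}}+\frac{(n-1)\psi_\rho}{V_\rho}+\frac{\Delta_{S^{n-1}}\psi}{\rho V_\rho}\right).$$
Differentiating the rescalings \eqref{rescale} with $s=1$ gives a space $\mathcal N$ of solutions of $\psi_t=\mathcal S\psi$, namely
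$$\psi=F_0^{-1}\Big(By\cdot DV-\frac{2\tr B}{n+q}V+x_0\cdot y\Big)+t_0,\qquad B\text{ symmetric}.$$
The next lemma says that all other solutions decay faster than the natural scale.

\begin{lemma}\label{lemlinear}
We have $\gamma<1$, and there is $k\in(1,2]$ with the following property. Let $\eta_0>0$, and suppose $\psi_t=\mathcal S\psi$ and $|\psi|\le1$ on $\{0<\rho<1,\ -1<t\le0\}$. Then there is $\psi_0\in\mathcal N$, with parameters bounded by $C=C(n,\alpha,\eta_0)$, such that
$$|\psi-\psi_0|\le C(\tau+\rho^{1/b})^k\qquad\text{for }\ \eta_0\tau^b\le\rho\le\tfrac12,\quad \tau\le\tfrac14.$$
\end{lemma}

\begin{proof}
In the variables $\eta$ and $t'=-\log\tau$ the equation is $\psi_{t'}=\mathcal A\psi$, where $\mathcal A=\mathcal S|_{t=-1}-b\eta\partial_\eta$. By Proposition \ref{propU}(iii), the leading radial part of $\mathcal A$ at $\eta=0$ is
\begin{equation}\label{bessel}
c\,\eta^{2-\sigma}\big(\partial_\eta^2+2\eta^{-1}\partial_\eta\big),\qquad c>0.
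\end{equation}
At infinity the coefficient of $\partial_\eta^2$ is asymptotic to a multiple of $\eta^{2-1/b}$. Choose $\xi=\xi(\eta)\in(0,\infty)$ so that
$$\mathcal A=\varpi^{-1}\partial_\xi(\varpi\,\partial_\xi)+c(\xi)\Delta_{S^{n-1}}.$$
Then $\varpi\approx\xi^{1+2/\sigma}$ near $0$, $(\log\varpi)'\sim-\xi/2$ at infinity, and $c(\xi)$ is positive and bounded. The Gaussian decay of $\varpi$ and Hardy's inequality at $\xi=0$ show that $\mathcal A$ is self-adjoint with compact resolvent on $L^2(\varpi\,d\xi\,d\theta)$. Since $1+2/\sigma>1$, the boundary $\xi=0$ has zero capacity. So, by the Caccioppoli inequality, solutions that are bounded near $\xi=0$ and grow at most polynomially are weak solutions in the form domain.

Let $\mu_{\ell,1}<\mu_{\ell,2}<\cdots$ be the eigenvalues of $-\mathcal A$ on spherical harmonics of degree $\ell$. By the min-max principle, $\mu_{\ell,j}$ is strictly increasing in $\ell$. By Sturm's theorem, the $j$-th eigenfunction has exactly $j-1$ zeros in $\xi$. An eigenfunction $e$ with eigenvalue $\mu$ corresponds to the solution $\tau^\mu e$. On $V$ we have $\rho V_\rho=Pz$, $V=(P-1)z$ and $\tau F_0=\gamma z(P-\beta)$, so we can read off four eigenvalues from $\mathcal N$:
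\begin{itemize}
\item the constants give $\mu_{0,1}=0$;
\item the functions $y_i/F_0$ give $\mu_{1,1}=1-\gamma$;
\item trace-free $B$ give the positive radial factor $\rho V_\rho/F_0$, so $\mu_{2,1}=1$;
\item $B=I$ gives a multiple of $\tau(2n-\sigma P)/(P-\beta)$, which has one zero, so $\mu_{0,2}=1$.
\end{itemize}
Hence $\gamma<1$. Also $\mu_{\ell,2}>1$ for $\ell\ge1$, and $\mu_{\ell,1}>1$ for $\ell\ge3$. Thus $\mathcal N$ accounts for all eigenvalues in $[0,1]$. Choose $k\in(1,2]$ not exceeding the next eigenvalue. Note that the elements of $\mathcal N$ are bounded for $\rho,\tau\le1$.

Let $\chi(\rho)$ be a cutoff that equals $1$ for $\rho\le2/3$ and vanishes for $\rho\ge3/4$. For $\tau\le1/2$, the function $(\partial_{t'}-\mathcal A)(\chi\psi)$ is bounded, by interior estimates, and is supported where $\xi^2\approx1/\tau$. Its weighted $L^2$ norm is therefore $O(e^{-c/\tau})$. Duhamel's formula gives $\psi_0\in\mathcal N$ with $\|\chi\psi-\psi_0\|_{L^2}\le C\tau^k$. By interior estimates, the desired bound follows on each fixed range $\eta_0\le\eta\le\eta_1$.

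In the region $\{2N\tau\le\rho^{1/b},\ \rho\le1/2\}$ we have $|\mathcal S\rho^j|\le C_j\rho^{j-1/b}$. Hence, for $N$ large, $\rho^{k/b}-N\tau\rho^{(k-1)/b}$ is a supersolution there, and it is comparable to $\rho^{k/b}$. Taking $\eta_1=(2N)^b$ and applying the maximum principle finishes the proof.
\end{proof}

The inequality $\gamma<1$ is equivalent to $\beta<1+n/\sigma$.

\section{Stability}\label{secstable}

We now prove Theorem \ref{thmstable}. Call a rescaling $v$ of a weak solution \emph{$\delta$-flat} if its matrix has norm at most $\delta$ and
$$V(y,t+\delta)\le v(y,t)\le V(y,t-\delta)\qquad\text{on }\overline B_1\times[-1,T].$$
This measures the position of the free boundary as well as the size of $v$. It forces $|T|\le\delta$.

\begin{lemma}\label{lemboundary}
Let $\delta$ be small. Suppose that the matrix of $v$ has norm at most $\delta$, and that $|v-V|\le\delta\rho$ on the parabolic boundary of $\overline B_1\times[-1,\min(T,1)]$. Then $v$ is $C\delta$-flat.
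\end{lemma}

\begin{proof}
On the parabolic boundary $F_0\approx\rho$, and in the cylinder $|G(Ay)-1|\le C\delta^2$. So the functions
$$V\big(y,\,t\pm(C\delta+C\delta^2(t+1))\big)$$
are lower and upper barriers with the correct boundary values. The lower barrier is nonpositive on the axis. The upper barrier vanishes on the axis until a time $t_1=O(\delta)$, when it equals $V(\cdot,0)=o(\rho)$. If $T>t_1$, comparison would give $v(\cdot,t_1)\le o(\rho)$, contradicting the definition of $T$. So both comparisons hold up to time $T$.
\end{proof}

\begin{proposition}\label{propimprove}
There are $\lambda,\delta_0\in(0,1)$ and $C$ such that the following holds. If $v$ is $\delta$-flat with $\delta\le\delta_0$, then it has a rescaling $\tilde v$, with $s=1$ and $|A-I|+|x_0|+|t_0|\le C\delta$, for which $\lambda^{-a}\tilde v(\lambda^by,\lambda t)$ is $\delta/2$-flat.
\end{proposition}

\begin{proof}
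We fix $\lambda$ at the end. Consider $\delta_j$-flat solutions $v_j$ with $\delta_j\to0$. It suffices to prove the conclusion along a subsequence, with $\lambda$ and $C$ independent of the sequence.

The Legendre transform $u_j$ is a viscosity solution of $u_t=G(A_jDu)(\det D^2u)^\alpha$, where $A_j$ is the matrix of $v_j$. Near any point where $0<|DU|<1$ we have $|u_j-U|\le C\delta_j$. In a small cylinder there, the implicit function theorem gives a smooth solution of the same equation that differs from $U$ by $O(\delta_j^2)$ in $C^{4,1/2}$. We now apply the small perturbation theorem of Wang \cite[Corollary 1.2]{W}. It states that if an equation is smooth and uniformly parabolic near a smooth solution, then any viscosity solution sufficiently close to it in $L^\infty$ is close to it in $C^2$, and bounded in $C^{2,1/2}$, on a smaller cylinder. Schauder estimates then show that
\begin{equation}\label{smooth}
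\psi_j=\frac{v_j-V}{\delta_jF_0}\quad\text{is bounded in every }C^l\text{, locally in }\{0<\rho<1,\ -1<t\le T_j\}.
\end{equation}
A subsequence converges to a solution of $\psi_t=\mathcal S\psi$ with $|\psi|\le1$.

By \eqref{bessel}, $\mathcal A\eta^\sigma$ has a positive limit at $\eta=0$. So we can choose $N$, and then $\eta_0\le1/2$, such that $\Psi=\tau^k(1-N\eta^\sigma)$ satisfies
\begin{equation}\label{Psi}
\Psi_t-\mathcal S\Psi\ge\tau^{k-1},\qquad \Psi\ge\tfrac12\tau^k\qquad\text{for }\eta\le\eta_0.
\end{equation}
Let $\psi_0$ be given by Lemma \ref{lemlinear}. Rescale $v_j$, with parameters $O(\delta_j)$, so that $\tilde\psi_j=(\tilde v_j-V)/(\delta_jF_0)$ converges to $\psi-\psi_0$ away from the axis. On the slice $\tau=1/4$ we still have $|\tilde\psi_j|\le C$ for $0<\rho\le1/2$, by flatness and Proposition \ref{propU}(iii).

It remains to improve the estimate near the axis. On the region $\{\eta\le\eta_0,\ \lambda\le\tau\le1/4\}$ consider
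$$V\pm C_1\delta_jF_0\Psi.$$
The perturbation is $\delta_j\rho$ times a smooth function of $(\rho^\sigma,t)$. It therefore changes $V_t$, $V_\rho$ and $V_{\rho\rho}$ by factors $1+O_\lambda(\delta_j)$, uniformly up to the axis. So the expression $\log\det D^2v+q\log(-v_t)$, evaluated on these functions, equals
$$\mp C_1q\,\delta_j(\Psi_t-\mathcal S\Psi)+O_\lambda(\delta_j^2).$$
By \eqref{Psi} they are upper and lower barriers for large $j$. They vanish on the axis. For $C_1$ large and independent of $\lambda$, they enclose $\tilde v_j$ on the parabolic boundary. Hence $|\tilde\psi_j|\le C\tau^k$ in this region.

Together with Lemma \ref{lemlinear}, this gives $|\tilde v_j-V|\le C\lambda^k\delta_jF_0$ on the parabolic boundary of $\overline B_{\lambda^b}\times[-\lambda,\tilde T_j]$ for large $j$. After the self-similar rescaling by $\lambda$, the error is at most $C\lambda^{k-1}\delta_j\rho$ and the matrix has norm at most $2\lambda^b\delta_j$. Since $k>1$, Lemma \ref{lemboundary} completes the proof once $\lambda$ is small.
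\end{proof}

\begin{proposition}\label{propcriterion}
If some rescaling of $v$ is $\delta$-flat with $\delta$ sufficiently small, then the flat side focuses, with a power rate, and \eqref{reg} holds. In the rescaled coordinates, the limit shape is within $C\delta$ of the unit ball. The hypothesis is satisfied if \eqref{focus} holds along one sequence $\tau_j\to0$.
\end{proposition}

\begin{proof}
Iterate Proposition \ref{propimprove}. We obtain $2^{-j}\delta$-flat rescalings, with $s=\lambda^j$, matrices $\lambda^{jb}A_j$, centers $x_j$ and time origins $t_j$, such that
$$|A_{j+1}-A_j|+\lambda^{-j\gamma}|x_{j+1}-x_j|+\lambda^{-j}|t_{j+1}-t_j|\le C2^{-j}\delta.$$
These parameters converge geometrically, and $t_j\to T$. Flatness at step $j$ places the flat side between two concentric balls in the rescaled coordinates, and it places $u$ between two time translates of $U$. This gives \eqref{focus} with a power rate. Applying the estimates \eqref{smooth} at each step gives \eqref{reg}.

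For the last assertion, take the rescalings $v_j$ at scale $\tau_j$ that send $U_E$ to $U$. Their matrices tend to $0$, and $v_j\to V$ locally uniformly. The function $v_j(y,-1)/\rho$ is monotone in $\rho$, and its limit at $\rho=0$ is the support function of the flat side. So it converges uniformly for $\rho\le1$, and Lemma \ref{lemboundary} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmstable}]
The rate and \eqref{reg} follow from Proposition \ref{propcriterion}.

Let $\Omega\in\mathcal O$, with $x_*=0$. If $\Omega'\to\Omega$ in $\mathcal K$, then convexity gives $(1-\ve)\Omega\subset\Omega'\subset(1+\ve)\Omega$ with $\ve\to0$. By comparison, $v'$ lies between the two functions
$$(1\pm\ve)\,v\big(y,(1\pm\ve)^{-n\alpha-1}t\big),$$
and $T'\to T$. Given $\delta>0$, choose a scale at which the rescaling of $v$ has matrix of norm at most $\delta$ and satisfies $|v-V|\le\delta\rho/2$, both on $\overline B_1\times[-2,-\frac12]$ and on $\partial B_1\times[-2,0]$. For $\ve$ small, the same rescaling of $v'$ satisfies the hypothesis of Lemma \ref{lemboundary}. Proposition \ref{propcriterion} shows that $\Omega'\in\mathcal O$ and that its shape is within $C\delta$ of $E$. This proves openness and continuity.

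For density, fix $E$. Let $\Omega$ be the epigraph of $U_E(\cdot,-s)$, cut off at a large fixed height, and let $s\to0$. Rescale at scale $s$ so that $U_E$ becomes $U$, and put $R=s^{-b}$. The matrix has norm $O(1/R)$, and $v(y,-1)=V(y,-1)$ for $\rho\le R$.

The normals with $\rho=R$ correspond to points at which $\Omega$ has a tangent inscribed ball of fixed radius, and at which $\partial_tU_E\ge c$. Comparison with these balls gives
$$V(y,t+C_0)\le v\le V(y,t-C_0)\qquad\text{for }\rho=R,\ |t|\le1,$$
with $C_0\ge1$ independent of $s$. Let $\varphi(\rho)$ be smooth and nondecreasing, equal to $1$ for $\rho\le1$ and to $\rho^2$ for $\rho\ge2$. Put $\omega=C_0e^{N(t+1)}\varphi(\rho)/R^2$, and consider $V(y,t\pm\omega)$.

The time derivative of this function is $V_t\,(1\pm N\omega)$. Its Hessian equals $D^2V$ for $\rho\le1$. For $\rho\ge1$ it differs from $D^2V$ by a factor $1+O(\omega\rho^{-1/b})$, and $\omega\rho^{-1/b}\to0$ uniformly as $R\to\infty$. Also $|G(Ay)-1|\le C\omega$. So these functions are barriers if we take $N$ large and then $R$ large. As in Lemma \ref{lemboundary}, they show that $v$ is $O(1/R)$-flat. By Proposition \ref{propcriterion}, $\Omega\in\mathcal O$ and its shape tends to $E$ as $s\to0$.
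\end{proof}

\section{Flat sides with symmetry}\label{secsym}

In this section we prove Theorem \ref{thmsym}. Let $W$ be the reflection group. We use non-degeneracy only through the following result of Huang-Wang-Zhou \cite[Proposition 2.2]{HWZ}, \cite[Lemma 2.1]{HWZ2}. For $0<t<T$, the function $v$ is smooth with $D^2v>0$ off the axis, and
\begin{equation}\label{ND}
v_{\xi\xi}\approx\rho^{-1}\ \ (\xi\perp y,\ |\xi|=1),\qquad v_{\rho\rho}\approx\rho^{\sigma-1}\qquad\text{for }0<\rho\le1,
\end{equation}
locally uniformly in $t\in(0,T)$. In particular $z=\int_0^\rho\rho\,v_{\rho\rho}\,d\rho\approx\rho^{1+\sigma}$. The constants in \eqref{ND} degenerate as $t\to T$, and our task is to find estimates that do not.

The set $\Sigma_1^T$ is convex and $W$-invariant, and it has empty interior. So $\Sigma_1^T=\{0\}$, and $r\to0$ as $(y,t)\to(0,T)$. Also $v\ge0$, so $z\le r\rho$.

\subsection{The level sets become round}

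\begin{lemma}\label{lemannulus}
On each compact subset of $\{y\ne0\}$ we have $D^2v\approx I$ and $r\approx z\approx1$, uniformly for $T/2\le t<T$.
\end{lemma}

\begin{proof}
We first check that $T<T_*$. Let $\mathcal E(\Omega,p)$ be the entropy of \cite{AGN}, normalized to be scale invariant, and let $\mathcal E(\Omega)=\sup_p\mathcal E(\Omega,p)$. We use the following facts from \cite[Sections 2--4]{AGN}. The entropy is concave in $p$, and its supremum is attained at a unique interior point. We have $\mathcal E(\Omega)\ge0$, and an upper bound for $\mathcal E(\Omega)$ bounds the ratio of circumradius to inradius. Finally, $\mathcal E(\Omega_t,p)$ is nonincreasing while $p$ is interior; this passes to weak solutions by approximation. By Fatou's lemma, $\mathcal E(\Omega,p)$ is upper semicontinuous up to the boundary.

Let $\mathcal E_\infty=\lim_{t\to T_*}\mathcal E(\Omega_t)$, and let $p_*$ be the final point of the flow. Applying monotonicity to the maximizing points at later times gives $\mathcal E(\Omega_t,p_*)\ge\mathcal E_\infty$. If $T=T_*$, then $p_*\in\partial\Omega_t$ for all $t$. A limit of the normalized bodies then has its entropy attained at a boundary point, and hence along a segment. This contradicts uniqueness.

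The speed bound and the Harnack inequality now give $F\approx1$ on compact subsets of $\{y\ne0\}$. So $\det D^2v(\cdot,T)\approx1$ there, in the Alexandrov sense. By Caffarelli's theorem \cite{Ca}, a contact set of $v(\cdot,T)$ with a supporting plane is either a point or has no extreme point other than $0$. It cannot contain a line, so in the second case it is a cone with vertex $0$. Since $\Sigma_1^T=\{0\}$, the function $v(\cdot,T)$ would then vanish on a ray. By symmetry and convexity it would vanish everywhere, which is impossible.

Thus $v(\cdot,T)$ is strictly convex. For an affine function $l$ slightly above a supporting plane at $y_0\ne0$, the set $\{v<l,\ t\le T\}$ is a small bowl-shaped domain. There the parabolic Pogorelov estimate \cite[Lemma 3.2]{HWZ} gives $(l-v)|D^2v|\le C$. Together with $\det D^2v\approx1$ this gives $D^2v\approx I$, and the bounds for $z$ and $r\ge z/\rho$ follow.
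\end{proof}

Let $\theta\in[0,\pi/2)$ be the angle between $x$ and $y$.

\begin{lemma}\label{lemround}
There is $\ve_0>0$ such that on $\mathcal R_0=\{0<\rho\le1,\ T/2\le t<T\}$,
$$D^2v\le C\,\frac r\rho\,I,\qquad \theta\le Cr^{\ve_0}.$$
\end{lemma}

\begin{proof}
For a unit root $e$ of $W$, write $x_e=x\cdot e$ and $y_e=y\cdot e$. By symmetry, $x_e$ vanishes on the mirror $\{y_e=0\}$. So $x_e/y_e$ is the mean of $v_{ee}$ over the segment from $y$ to the mirror.

On the parabolic boundary of $\mathcal R_0$ we have $r\approx1$, $D^2v\le C/\rho$ and $x_e/y_e\approx1/\rho$. If $y$ is nearly parallel to $\pm e$, the last estimate follows from $x\cdot y\approx\rho$. Otherwise $v_{ee}\approx1/\rho$ on the whole segment, by \eqref{ND} and Lemma \ref{lemannulus}. Each test function below tends to zero at the axis, uniformly for $t\le T'<T$. So the maximum principle applies without any boundary condition there.

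\emph{Step 1.} Let $e,f$ be simple roots with $e\cdot f<0$, and work in the wedge $\{y_e>0,\ y_f>0\}$. By \eqref{chain},
\begin{equation}\label{Lef}
L(x_ey_f)=L(x_fy_e)=2\,e\cdot f-(n+2-q)\frac{y_ey_f}{1+\rho^2}\le2\,e\cdot f<0.
\end{equation}
For $\Lambda$ large, $\Lambda x_ey_f-x_fy_e$ is therefore a supersolution. It vanishes on the walls and is nonnegative on the parabolic boundary, so it is nonnegative. The same holds with $e$ and $f$ exchanged. The Coxeter graph is connected and the simple roots form a basis. Hence, in the fundamental chamber, $x_e/y_e\approx r/\rho$ for every simple root $e$.

\emph{Step 2.} Let $\mathcal D=y_e\partial_e$ and $\varphi=\mathcal Dv=x_ey_e\ge0$. Differentiate the equation once and twice along the dilations generated by $\mathcal D$. This gives
$$L\varphi=2+\mathcal D\Gamma,\qquad L\mathcal D\varphi\ge v^{ik}v^{jl}\varphi_{ij}\varphi_{kl}+\mathcal D^2\Gamma.$$
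For $\Lambda$ large, the function
$$\mathcal D\varphi-\Lambda\varphi=y_e^2v_{ee}-(\Lambda-1)x_ey_e$$
is nonpositive on the parabolic boundary. At a positive interior maximum we have $y_e\ne0$ and $\mathcal D^2\varphi=\Lambda\mathcal D\varphi$. Hence
$$y_e^2\varphi_{ee}=(\Lambda-1)\mathcal D\varphi\ge(\Lambda-1)y_e^2v_{ee}.$$
It follows that $L(\mathcal D\varphi-\Lambda\varphi)\ge(\Lambda-1)^2-C\Lambda>0$ there, a contradiction. So $v_{ee}\le Cx_e/y_e$. With Step 1 and symmetry, this proves the Hessian bound.

\emph{Step 3.} Return to the wedge of Step 1. By \eqref{chain}, \eqref{Lef} and the Hessian bound,
$$L(r^{\ve_0}x_ey_f)\le r^{\ve_0}(2\,e\cdot f+C\ve_0)<0$$
for $\ve_0$ small. The function $x_ey_f-x_fy_e$ is annihilated by $L$ and vanishes on both walls. Therefore
$$|x_ey_f-x_fy_e|\le Cr^{\ve_0}x_ey_f\le Cr^{1+\ve_0}\rho.$$
Reflections in $e$ and $f$ extend the outer inequality to all of $\mathcal R_0$. By symmetry it also holds for every $W$-translate of $e\wedge f$. These translates span $\bigwedge^2\R^n$, which is an irreducible representation of $W$ by Steinberg's theorem \cite[Ch.~V, \S2, Exercise 3]{B}. Thus $|x\wedge y|\le Cr^{1+\ve_0}\rho$.
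\end{proof}

\subsection{Comparison of steepness}
Along the self-similar solution, put $\upsilon=\log(\rho/r^{\beta-1})$. Then $r\partial_r\upsilon=m(P-\beta)$. By Proposition \ref{propU} we can write $1/P=h(\upsilon)$, where $h:\R\to(0,\infty)$ is an increasing diffeomorphism with $h'=h(1-m)/m$. Near $-\infty$, $h$ is analytic in $e^{\sigma\upsilon}$. On the set $\{h\le4\}$ we have $h\approx h'\approx e^{\sigma\upsilon}$, and all derivatives of $h$ are $O(h)$. For $w\in\R$ set
$$Z_w(r,\rho)=r\rho\,h(\upsilon-w).$$
The relation $z=Z_w(r,\rho)$ holds, at all times, on the solution $e^wU(x,e^{(n\alpha-1)w}t)$. This solution equals $U_E$ for some ball $E$. For our solution $v$ we define a function $w=w(y,t)$ by $z=Z_w(r,\rho)$.

\begin{proposition}\label{propsteep}
The function $w$ is bounded on $\mathcal R=\{0<\rho\le\rho_1,\ t_1\le t<T\}$, for some $\rho_1>0$ and $t_1<T$.
\end{proposition}

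\begin{proof}
We choose $\mathcal R$ so that $r$ is as small as we need on it.

\emph{Step 1: strict radial barriers.} For a function $Z(r,\rho)$ put $N=(\rho-Z_r)/Z_\rho$ and
$$\mathcal P[Z]=NZ_{\rho\rho}+2Z_{r\rho}+\frac{Z_{rr}}N+(n-1)\Big(\frac{Z_\rho}r+\frac{Z_r}\rho\Big)-\sigma.$$
If $z=Z(r,\rho)$ on a radial solution of \eqref{model}, then $N=u_{rr}$, and \eqref{chain} gives $\mathcal P[Z]=0$. So $\mathcal P[Z_w]=0$ for every $w$.

The linearization $\mathcal P'$ at $Z_0$ has principal part $N^{-1}(\partial_r+N\partial_\rho)^2$. It annihilates the constants, and it annihilates
$$H=-\partial_wZ_w|_{w=0}=r\rho\,h'=\frac{1-m}{m}\,U.$$
By \eqref{system}, $r\partial_r\log H=\frac Pm\frac{dQ}{dP}$ along the profile. Hence, on $\{h\le4\}$,
$$\mathcal P'[H^{1+\ve}]=\ve(1+\ve)H^{\ve-1}\frac{(H_r+NH_\rho)^2}{N}=\ve(1+\ve)H^\ve\,\frac{(1-m)P}{m^3Q}\Big(\frac{dQ}{dP}\Big)^2\ge c_\ve H^\ve.$$
On the same set,
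$$H\approx Z_0\approx r^\beta h^{1+1/\sigma},\qquad \rho\approx r^{\beta-1}h^{1/\sigma},\qquad \rho\,\partial_\rho Z_0\approx Z_0,\qquad \rho-\partial_rZ_0\approx\rho.$$
So $Z^\pm=Z_0\pm H^{1+\ve}$ is a relative perturbation of $Z_0$ of size $O(H^\ve)$, together with its scaled derivatives. The quadratic error in $\mathcal P$ is $O(H^{2\ve})$. Fix $\ve$ so small that $hr^{\ve_0/3}+\rho^2=o(H^\ve)$ as $r\to0$, uniformly on $\{h\le4\}$. Then for small $r$,
$$\pm\mathcal P[Z^\pm]\ge cH^\ve.$$

Now let $\tilde Z^\pm(r,\rho)=e^{w_\pm}Z^\pm(r,e^{-w_\pm}\rho)$, with constants $w_-\le0\le w_+$ to be chosen. This operation preserves $\mathcal P$. In the rest of the proof, $h$ stands for $h(\upsilon-w_\pm)$. Since $\rho\le e^{-w_-}\rho$, we obtain, uniformly in $w_\pm$ on $\{h\le4\}$,
\begin{equation}\label{gain}
\mathcal P[\tilde Z^+]\ge C_2\,hr^{\ve_0/3},\qquad -\mathcal P[\tilde Z^-]\ge C_2\,(hr^{\ve_0/3}+\rho^2),
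\end{equation}
where $C_2$ is as large as we wish if $r$ is small.

\emph{Step 2: non-radial barriers.} Put
$$\kappa=\pm r^{-\ve_0/3},\qquad \chi=1-\cos\theta,\qquad \mathcal Z^\pm(x,y)=\tilde Z^\pm(r,\rho)(1+\kappa\chi).$$
By Lemma \ref{lemround}, $\kappa^2\theta\le C/|\kappa|$. We claim that
\begin{equation}\label{claim}
\pm L(z-\mathcal Z^\pm)<0\quad\text{at each point of }\mathcal R\text{ where }h\le4\text{ and }D_y(z-\mathcal Z^\pm)=0.
\end{equation}
We drop the superscripts. By \eqref{chain},
\begin{equation}\label{Lz}
L(z-\mathcal Z)=\sigma-J+(y-\mathcal Z_x)\cdot D\Gamma,\qquad J=v_{ij}\mathcal Z_{x_ix_j}+2\mathcal Z_{x_iy_i}+v^{ij}\mathcal Z_{y_iy_j}.
\end{equation}
The term involving $\Gamma$ lies in $[-C\rho^2,0]$.

To compute $J$, divide $x$, $y$ and $z$ by the values of $r$, $\rho$ and $r\rho$ at the point. This leaves $J$ unchanged. After a rotation, $y=e_n$, $x=e_n+O(\theta)$, and $M\ge cI$ by Lemma \ref{lemround}. Put $\zeta=\tilde Z\approx h$. The first and second derivatives of $\tilde Z$ are $O(\zeta)$, and $N\approx1/\zeta$. Splitting $\R^n=\R^{n-1}\times\R$, we find
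\begin{align*}
\mathcal Z_y&=(1+\kappa\chi)\tilde Z_\rho\,(e_n+\xi),\qquad \xi\perp e_n,\quad|\xi|\le C|\kappa|\theta,\\
\mathcal Z_x&=\tilde Z_re_n+O(\zeta\kappa\theta),\\
\mathcal Z_{yy}&=\diag\big((\tilde Z_\rho+\kappa\zeta)I,\ (1+\kappa\chi)\tilde Z_{\rho\rho}\big)+O(\zeta\kappa\theta),\\
\mathcal Z_{xx}&=\diag\big((\tilde Z_r+\kappa\zeta)I,\ \tilde Z_{rr}\big)+O(\zeta\kappa\theta),\\
\tr\mathcal Z_{xy}&=\tilde Z_{r\rho}-(n-1)\kappa\zeta+O(\zeta\kappa\theta).
\end{align*}
There is no error in the $nn$ entry of $\mathcal Z_{yy}$, because $\kappa\chi$ is constant along rays in $y$.

The critical point condition is $M\mathcal Z_y=y-\mathcal Z_x$, that is,
$$M(e_n+\xi)=\frac{N}{1+\kappa\chi}\,e_n+O(\kappa\theta).$$
Let $M'$ be the upper left $(n-1)\times(n-1)$ block of $M$, and put $d=\tr(M'+M'^{-1}-2I)\ge0$. Reading first the tangential components and then the last component, we obtain
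$$M=\diag\Big(M',\frac N{1+\kappa\chi}\Big)+O\big(\kappa\theta(1+d)\big).$$
Since $M\ge cI$ and $N\ge c$, it follows that
$$M^{-1}=\diag\big(M'^{-1},1/N\big)+O\big(\kappa\theta(1+d)\big).$$
The factors $1+\kappa\chi$ cancel in the product of the $nn$ entries of $M$ and $\mathcal Z_{yy}$. Therefore
$$J-\sigma=\mathcal P[\tilde Z]+\kappa\zeta d+\tilde Z_\rho\tr(M'-I)+\tilde Z_r\tr(M'^{-1}-I)+O\big(\zeta\kappa^2\theta(1+d)\big).$$
Both traces are $O(d+\sqrt d)$. The term $\kappa\zeta d$ absorbs the last three terms, up to an error $C\zeta/|\kappa|$. Hence
$$\pm(J-\sigma)\ge\pm\mathcal P[\tilde Z^\pm]-Chr^{\ve_0/3},$$
and \eqref{claim} follows from \eqref{gain} and \eqref{Lz}.

\emph{Step 3: comparison.} On $\{h\le4\}$, the function $\mathcal Z^\pm$ is within a factor $2$ of $Z_{w_\pm}=r\rho h$. On the parabolic boundary of $\mathcal R$ we have $r\approx1$ and $z\approx\rho^{1+\sigma}$. So we can choose $w_+$ large enough that $h<4$ and $\mathcal Z^+\le z$ there. We can also choose $-w_-$ large enough that $z\le\mathcal Z^-$ there wherever $h\le4$. Both $z-\mathcal Z^\pm$ tend to zero at the axis, uniformly for $t\le T'<T$.

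Consider $\mathcal Z^-$. Where $h=4$ we have $\mathcal Z^-\ge2r\rho>z$. So \eqref{claim} rules out a positive maximum of $z-\mathcal Z^-$ on $\{h\le4\}$. Hence $z\le2Z_{w_-}$ on all of $\mathcal R$.

Consider $\mathcal Z^+$. Up to the first time at which $h$ reaches $4$, \eqref{claim} gives $z\ge\mathcal Z^+$. Since $z\le r\rho$, this implies $h\le2$. So there is no such time, and $z\ge\frac12Z_{w_+}$ on $\mathcal R$. These two inequalities bound $w$.
\end{proof}

\subsection{The blow-up limit}
From now on $\tau=T-t$, and $\zeta=z/(r\rho)\in(0,1]$. Proposition \ref{propsteep} says that
\begin{equation}\label{steep}
\rho\approx r^{\beta-1}\zeta^{1/\sigma}.
\end{equation}
Along a ray in $x$ we have $u_r=\rho\cos\theta\approx\rho$. Integrating \eqref{steep} along the ray gives, near $(0,T)$,
\begin{equation}\label{profile}
u\approx\big(r^{l}-R^{l}\big)_+^{1+1/\sigma},\qquad l=\frac{\sigma\beta}{1+\sigma},
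\end{equation}
where $R$ is the radius of $\Sigma_1^t$ in the direction of the ray. The John ellipsoid of $\Sigma_1^t$ is a ball, by symmetry, so these radii are comparable to each other.

We claim that $R\approx\tau^\gamma$. Fix $t$, and a point $x$ at twice the largest radius. At all later times we have, at this point, $u\le CR^\beta$ and $\rho\approx R^{\beta-1}$. Lemma \ref{lemround} gives
$$u_t\ge c(\rho/r)^{n\alpha}\ge cR^{\beta-1/\gamma},$$
so $\tau\le CR^{1/\gamma}$. Conversely, let $R$ be the smallest radius. For a suitable constant $C_\Lambda$, the function
$$\Lambda R^\beta\,U\big(2x/R,\ -1+C_\Lambda R^{-1/\gamma}(t'-t)\big)$$
solves \eqref{model} in $(x,t')$. It is a supersolution of the flow because $G\le1$. For $\Lambda$ large it lies above $u$ on the parabolic boundary of $B_R\times[t,T]$, by \eqref{profile}. So the flat side survives for a time $cR^{1/\gamma}$, which proves the claim.

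The Harnack inequality and $v(\cdot,T)\ge0$ give $F\le Cv/\tau$. Together with Lemma \ref{lemround}, \eqref{steep} and \eqref{profile}, this shows that the rescalings
$$v^s(y,t)=s^{-a}v(s^by,T+st)$$
have $D^2v^s\approx I$ on compact subsets of $\{y\neq0,\ t<0\}$, uniformly as $s\to0$. The Evans-Krylov and Schauder estimates bound all their derivatives there. Let $\mathcal X$ be the set of subsequential limits as $s\to0$. It is compact and invariant under self-similar rescaling. Its elements solve \eqref{dual} with $G\equiv1$, and they are radial by Lemma \ref{lemround}. They satisfy \eqref{steep} and \eqref{profile}, with $R\approx\tau^\gamma$ and $\tau=-t$.

\begin{lemma}\label{lemlimit}
The set $\mathcal X$ contains the Legendre transform of $U_E$ for some ball $E$.
\end{lemma}

\begin{proof}
For an element of $\mathcal X$, put $\mathcal D=\rho\partial_\rho$ and $p=\rho^2v_{\rho\rho}/z$. Then
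$$zL\log\rho=(n-1)\zeta-\frac1p,\qquad zL\log r=(n-1)\zeta-p\zeta^2,\qquad zL\log z=\sigma-p,$$
$$\mathcal D\log r=p\zeta,\qquad \mathcal D\log z=p,\qquad z\,v^{ij}f_if_j=\frac{(\mathcal Df)^2}{p}\quad\text{for radial }f.$$
We have $w=\log\rho-(\beta-1)\log r-h^{-1}(\zeta)$, and $\zeta\,(h^{-1})'(\zeta)=m/(1-m)$ is smooth on $[0,1]$. So $zLw$ and $\mathcal Dw$ are smooth functions of $(\zeta,p)\in[0,1]\times(0,\infty)$. Both vanish at the value $p_0(\zeta)=P/Q$ taken by the self-similar solution, and
$$\mathcal Dw=\frac{1-p/p_0}{1-m}.$$
Hence there is a smooth function $B(\zeta,p)$ such that
$$\mathcal Lw=0,\qquad \mathcal L=zL+B\,\mathcal D.$$
At $\zeta=0$ we have $p_0=1+\sigma$, $\sigma\mathcal Dw=1+\sigma-p$ and $\sigma zLw=p-\sigma-(1+\sigma)/p$. Thus $B(0,p)=(p+1)/p$.

Let $\bar w$ be the supremum of $w$ over all elements of $\mathcal X$ and all points. We show that it is attained. The quantity $Y=z/\tau^a$ is scale invariant, and
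\begin{equation}\label{LY}
\mathcal L\log Y=\sigma-p+Bp-\frac{aqz}{\tau F},\qquad \mathcal L(Y-\log Y)=(Y-1)\,\mathcal L\log Y+pY.
\end{equation}
For $\delta>0$, compactness and scale invariance show that $w-\delta(Y-\log Y)$ attains its supremum, at a point with $\tau=1$. At this point $\mathcal L(Y-\log Y)\ge0$ and $\mathcal Dw=\delta(Y-1)p$. As $\delta\to0$, the values at these points satisfy $w\to\bar w$ and $\delta Y\to0$. So $p/p_0\to1$. The equation $F^{-q}=p\zeta(r/\rho)^n$ and \eqref{steep} then give
$$\frac z{\tau F}\approx\frac{\zeta\,r^{1/\gamma}}{\tau}.$$

Suppose that $Y\to0$ along a subsequence. By \eqref{profile}, $\zeta\to0$ and $r\approx1$. So $\mathcal L\log Y\to\sigma+1$, and $\mathcal L(Y-\log Y)<0$ by \eqref{LY}. Suppose instead that $Y\to\infty$. Then $\zeta\approx1$ and $r\to\infty$. So $\mathcal L\log Y\to-\infty$, and again $\mathcal L(Y-\log Y)<0$. Both cases are impossible. Hence the points stay in a compact subset of $\{y\ne0\}$, and $\bar w$ is attained.

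By the strong maximum principle, some element of $\mathcal X$ has $w\equiv\bar w$ for $t\le-1$. The relation $u=Z_{\bar w}(r,u_r)$ is a first order ODE, whose positive solutions are the time slices of $U_E$ for a fixed ball $E$. The equation then gives $u(x,t)=U_E(x,t-t_0)$ for $t\le-1$. The rescalings of this element with $s\to\infty$ converge to $U_E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsym}]
By Lemma \ref{lemlimit}, there is a sequence $s_j\to0$ along which $v^{s_j}$ converges to the Legendre transform of $U_E$ on $\{y\ne0,\ t<0\}$. At $t=-1$ we have $\partial_\rho(v^s/\rho)=z/\rho^2\le C\rho^{\sigma-1}$ for $\rho\le1$, by \eqref{steep}. So the rescaled flat sides converge to $E$.

By \eqref{profile}, the rescaled graphs $u^s$ are locally bounded up to $t=0$, and hence locally Lipschitz in $x$. They are nondecreasing in $t$. Given $\ve>0$, there is $\Lambda$ such that on $B_1(x_0)\times[t_0,0]$ they lie below the supersolution
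$$u^s(x_0,t_0)+\ve+\Lambda|x-x_0|^2+(2\Lambda)^{n\alpha}(t-t_0).$$
So they are equicontinuous up to $t=0$. Thus \eqref{focus} holds along $s_j$, with $x_*=0$. Proposition \ref{propcriterion} shows that the full limit exists, and its shape must be the ball $E$.
\end{proof}

\end{document}
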